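\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{notation*}{Notation}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}

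\begin{document}

\title[Nonlinear instability of capillary-gravity waves]{Spectrally stable capillary-gravity waves\\ are nonlinearly unstable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Surface tension makes small periodic traveling waves on water of finite depth spectrally stable in an unbounded region of Bond numbers and wave numbers, located by Hur and Yang and by Sun and Wahl\'en. We prove that, at every point of this region, every wave of sufficiently small nonzero amplitude is a nonlinearly unstable solution of the two-dimensional water wave equations. Perturbations of size $\delta$ in any Sobolev space $H^s(\R)$ reach an amplitude independent of $\delta$ within time $O(\delta^{-8})$, and no modulation of the phase absorbs them. The linearized flow, by contrast, is bounded for all time up to such a modulation.

We also construct solutions that converge to the wave at the rate $1/|t|$ as $t\to-\infty$. They are quasi-periodic in space, and periodic for a dense set of Bond numbers. The cause of the instability is an explosive resonance among three neutral Bloch modes of the wave. We show that it is present at all parameter values in the region by continuing its coefficient analytically to infinite wave number.
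\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A two-dimensional ideal fluid moves irrotationally over a flat bed, under gravity and surface tension. We choose units in which the undisturbed depth and the gravitational acceleration are $1$. In a frame moving at speed $c$, the surface elevation $\eta(t,x)$ and the velocity potential $\phi(t,x,y)$ obey
\begin{equation}\label{ww}
\begin{aligned}
&\phi_{xx}+\phi_{yy}=0&&\text{for }0<y<1+\eta,\\
&\phi_y=0&&\text{at }y=0,\\
&\eta_t-c\eta_x+\eta_x\phi_x=\phi_y&&\text{at }y=1+\eta,\\
&\phi_t-c\phi_x+\tfrac12|\nabla\phi|^2+\eta=\beta(1+\eta_x^2)^{-3/2}\eta_{xx}&&\text{at }y=1+\eta.
\end{aligned}
\end{equation}
Here $\beta>0$ is the Bond number, and the Bernoulli constant is absorbed in $\phi$. For a nonresonant wave number $\kappa>0$ there are steady waves of period $P=2\pi/\kappa$ and small amplitude $\eps$. We ask whether they are stable.

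Without surface tension, the known results point to instability. The Benjamin--Feir instability was proved in \cite{BM,NS,BMV}, instability away from the origin of the spectral plane in \cite{HY23,BCMV}, and nonlinear modulational instability in \cite{ChS}.

Surface tension changes the spectral picture. Hur and Yang \cite{HY}, Sun and Wahl\'en \cite{SW}, and Hsiao and Maspero \cite{HM} justified the modulational criterion of Djordjevic and Redekopp \cite{DR}; see \cite{HMPS} for Wilton ripples. Moreover, \cite{HY,SW} found an unbounded region $\cS$ of the $(\beta,\kappa)$-plane where the entire spectrum is imaginary. There the wave is modulationally stable, and no eigenvalues of opposite Krein signatures collide. These waves are the natural candidates for stable periodic solutions of \eqref{ww}. (Three-dimensional perturbations, studied in \cite{HTW}, are not considered here.)

Their nonlinear stability has been open, and existing theory does not suggest an answer. The passage from linear to nonlinear instability for water waves with surface tension \cite{RT,SZ} requires an exponentially growing mode. In the other direction, cnoidal waves of the Korteweg--de Vries equation are stable under localized perturbations up to a modulation of the phase, both linearly \cite{Ro} and nonlinearly \cite{BdR}.

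We show that the small waves in $\cS$ are all linearly stable in this modulated sense, and all nonlinearly unstable.

\subsection*{Overview of the analysis}
Sections \ref{s:waves} and \ref{s:form} describe the region $\cS$ and set up the problem. In Section \ref{s:res} we find three neutral Bloch modes of the wave, all of positive Krein signature, whose Floquet exponents add up to $\kappa$ and whose frequencies add up to $0$. Physically, the wave decays into three longer waves, one of which runs backward. The amplitudes formally satisfy
\begin{equation}\label{twi}
\dot A_1=|\Gamma|\bar A_2\bar A_3,\qquad \dot A_2=|\Gamma|\bar A_3\bar A_1,\qquad \dot A_3=|\Gamma|\bar A_1\bar A_2,
\end{equation}
which has the solution $A_j=-1/(|\Gamma|t)$ if $\Gamma\ne0$. To leading order in $\eps$, the coefficient $\Gamma$ is a four-wave interaction coefficient on an analytic curve of resonances. We follow that curve to infinite wave number, where one capillary term dominates. A count of eigenvalues then excludes all further resonances for a generic triad.

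Explosive resonance goes back to Cherry \cite{Ch}. It was found formally in layered shear flows by Craik and Adam \cite{CA}, and used rigorously for conservation laws by Joly, M\'etivier and Rauch \cite{JMR}. For water waves near rest, where triads are not explosive, the three-wave approximation was justified on its natural time scale in \cite{ScW}.

Since the growth is algebraic, errors may be allowed to grow only algebraically. The equations are quasilinear, however, and translation invariance produces a Jordan block. Section \ref{s:lin} constructs a conserved form for the linearized flow that controls everything except the phase. Section \ref{s:shadow} deduces that an approximate solution within $O(1/|t|)$ of the wave is shadowed by an exact one, however long its time interval. Sections \ref{s:formal} and \ref{s:main} build the approximate solutions and conclude.

Several general ideas are borrowed. Phase-modulated norms come from \cite{JNRZ,Ro}, and approximate solutions of high order from Grenier \cite{Gr}. Time derivatives are used in the energy estimates as in \cite{RT}. Expansions in $1/t$ and $\log|t|$ are classical for ordinary differential equations \cite{KF}. We localize by prescribing a curved blow-up time, in the spirit of \cite{KL}.

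\subsection*{Summary of the main results}
Let $(\beta,\kappa)\in\cS$, let $\eps\neq0$ be small, and let $u_*$ be the wave, written in the variables $u=(\eta,w)$ with $w=\partial_x(\phi|_{y=1+\eta})$. The main result is Theorem \ref{t:main}. It implies the following.

\smallskip
\emph{For every $s$ there is $\delta_0>0$ such that, for every small $\delta>0$, some solution of \eqref{ww} on a time interval $[0,T_\delta]$, with $T_\delta=O(\delta^{-8})$, satisfies}
\[
\|u(0)-u_*\|_{H^s(\R)}\le\delta\qquad\text{and}\qquad
\sup_x|\eta(T_\delta,x+P)-\eta(T_\delta,x)|\ge\delta_0 .
\]

\smallskip
Thus the surface moves a fixed distance away from every $P$-periodic profile. Table \ref{tab} lists the results.

\begin{table}[h]
\begin{tabular}{llll}
\hline
Perturbations&Small waves in $\cS$&Conclusion&Result\\
\hline
localized, linearized flow&all&bounded modulo phase&Theorem \ref{t:lin}\\
quasi-periodic&all&unstable&Theorem \ref{t:qp}\\
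subharmonic&a dense set&unstable&Corollary \ref{c:sub}\\
localized&all&unstable, even modulo phase&Theorem \ref{t:main}\\
\hline
\end{tabular}
\smallskip
\caption{Stability and instability in the region $\cS$.}\label{tab}
\end{table}

No step relies on numerical computation, and the only input from the earlier spectral theory is Proposition \ref{p:known}. We prove nothing outside $\cS$, where the computations in \cite{HY} indicate spectral instability.

\section{Steady waves and the region of spectral stability}\label{s:waves}

\subsection{Hamiltonian form}
Let $\Psi$ be the stream function. It is harmonic in the fluid, with $\Psi=0$ on the bed and $\Psi_y-\eta_x\Psi_x=w$ on the surface. Write $K(\eta)w$ and $(V,B)$ for the surface values of $\Psi$ and $(\Psi_y,-\Psi_x)$. Then \eqref{ww} reads
\begin{equation}\label{ham}
u_t=F(u):=J\begin{pmatrix}H_\eta\\H_w\end{pmatrix},\qquad J=-\partial_x\begin{pmatrix}0&1\\1&0\end{pmatrix},
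\end{equation}
where
\[
H_\eta=\eta-cw-\frac{\beta\eta_{xx}}{(1+\eta_x^2)^{3/2}}+\frac{V^2-B^2}2+\eta_xVB,\qquad H_w=K(\eta)w-c\eta
\]
are the variational derivatives of the Hamiltonian $H$; see \cite{CrS,La}. There are three local conservation laws,
\begin{equation}\label{cons}
\rho'(u)F(u)=-\partial_x\Phi(u),\qquad \rho(u)=(\eta,\ w,\ \eta w),
\end{equation}
with fluxes
\[
\Phi=\Big(H_w,\ H_\eta,\ \eta H_\eta-\tfrac12\eta^2-\beta(1+\eta_x^2)^{-1/2}+\tfrac12\int_0^{1+\eta}(\Psi_y^2-\Psi_x^2)\,dy\Big).
\]
To check the third, note that $w=V+\eta_xB$, that $\partial_xK(\eta)w=\eta_xV-B$, and that the last term of $\Phi$ has derivative $\frac12\eta_x(V^2-B^2)-VB$.

\subsection{The stable region}
Put
\[
W(k)=k\sqrt{(1+\beta k^2)\,k^{-1}\tanh k},\qquad c_0=W(\kappa)/\kappa .
\]
The function $W$ is odd and real analytic, with $W'>0$ and $W'(0)=1$. As $k\to\infty$, it is asymptotic to $\beta^{1/2}k^{3/2}$, together with its derivatives.

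If $W(n\kappa)\ne nW(\kappa)$ for all integers $n\ge2$, there is an analytic curve of smooth, even, $P$-periodic steady solutions of mean zero \cite[Section 2]{HY},
\begin{equation}\label{stokes}
u_*=2\eps\,(1,\,W(\kappa)\coth\kappa)\cos\kappa x+O(\eps^2),\qquad c=c_0+O(\eps^2).
\end{equation}
Changing the sign of $\eps$ shifts the wave by half a period. We write $L=F'(u_*)$. A \emph{Bloch wave of exponent $\mu$} is a function with $g(x+P)=e^{i\mu P}g(x)$, and $L_\mu$ denotes the restriction of $L$ to such functions.

With $\sigma=\tanh^2\kappa$ and $Y=1+\beta\kappa^2$, let
\begin{equation}\label{index}
\begin{aligned}
\ind(\beta,\kappa)={}&\frac{(3-\sigma)(7-6\sigma)Y^2+3(\sigma^2+2\sigma-4)Y+9\sigma}{Y(3-(3-\sigma)Y)}\\
&-\frac{6\kappa(1-\sigma)^2Y+12\sigma^{1/2}(1-\sigma)Y+8\sigma^{3/2}}{\kappa(1-W'(\kappa)^2)} .
\end{aligned}
\end{equation}
This is a positive multiple of the coefficient $\mathsf e_{\rm WB}$ of \cite{HM}, taken at depth $\kappa$ and surface tension $\beta\kappa^2$.

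\begin{proposition}[Modulational criterion \cite{HY,SW,HM}]\label{p:known}
Suppose that $W(n\kappa)\neq nW(\kappa)$ for $n\ge2$ and that $W'(\kappa)\ne1$. For small $\mu$ and $\eps$, the operator $L_\mu$ has four eigenvalues near $0$. Two of them have the form $\lambda_\pm=-i\mu(W'(\kappa)-c_0+o(1))$, and
\[
\lim_{\mu\to0}\mu^{-2}(\lambda_+-\lambda_-)^2=-A\eps^2+o(\eps^2),
\]
where $A$ is a positive multiple of $W''(\kappa)\ind(\beta,\kappa)$.
\end{proposition}

\begin{definition}[The stable region]
The set $\cS$ consists of the pairs $(\beta,\kappa)$ with the following properties.
\begin{itemize}
\item[(S1)] The equation $|W(k)|+|W(N\kappa-k)|=NW(\kappa)$ has no solution with $k\in\R$ and $N$ a positive integer, other than $(N,k)=(1,0),(1,\kappa),(2,\kappa)$.
\item[(S2)] $W'(\kappa)\ne1$ and $W''(\kappa)\ind(\beta,\kappa)>0$.
\end{itemize}
\end{definition}

Condition (S1) excludes Wilton ripples and collisions of opposite Krein signatures, and (S2) is modulational stability. These are the conditions that delimit the stable region in \cite[Figure 2]{HY}. They hold for the waves proved spectrally stable in \cite{SW}, so $\cS$ is nonempty and unbounded.

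\begin{lemma}[Dispersion in $\cS$]\label{l:S}
The set $\cS$ is open. On it, $W''(\kappa)>0$, $W'(\kappa)>1$, and
\begin{equation}\label{super}
W(k)+W(\kappa-k)<W(\kappa)\qquad\text{for }0<k<\kappa .
\end{equation}
\end{lemma}

\begin{proof}
By (S1), the function $|W(k)|+|W(2\kappa-k)|-2W(\kappa)$ is positive for $k\neq\kappa$. Hence $W''(\kappa)>0$, in view of (S2), and $W(2\kappa)>2W(\kappa)$. The latter means that $y:=(3-\sigma)Y/3>1$. The first numerator in \eqref{index} equals
\[
\frac9{3-\sigma}\big[(7-6\sigma)y^2+(\sigma^2+2\sigma-4)y+\sigma(3-\sigma)\big].
\]
The bracket is $3-\sigma$ at $y=1$ and increases for $y\ge1$. So the first fraction in \eqref{index} is negative, and $\ind>0$ forces $W'(\kappa)>1$. This gives \eqref{super} for small $k$, and then for all $k$ by (S1).

The trivial solutions in (S1) are therefore nondegenerate. Since $W$ grows superlinearly, only a bounded set of $(N,k)$ matters, and $\cS$ is open.
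\end{proof}

\begin{notation*}
From now on $(\beta,\kappa)\in\cS$ and $\eps\ne0$ is small. Constants may depend on $\eps$ unless we say otherwise. The average of a periodic function is denoted by $\av$, and $C^n$ is the space of functions with $n$ bounded continuous derivatives.
\end{notation*}

\section{Formulation of the stability problem}\label{s:form}

\subsection{Linearized equations and function spaces}
The shape derivative formula \cite{La} gives $F'(u)=J\cH(u)$. For $v=(\zeta,\varpi)$ and $v^\sharp=K(\eta)(\varpi-(B\zeta)_x)$, the Hessian is
\begin{equation}\label{hess}
\cH(u)v=\begin{pmatrix}(V-c)\varpi+Bv^\sharp_x+(1+BV_x)\zeta-\beta\big((1+\eta_x^2)^{-3/2}\zeta_x\big)_x\\ v^\sharp+(V-c)\zeta\end{pmatrix}.
\end{equation}
We put $\cH_*=\cH(u_*)$. Since $(H_\eta,H_w)$ is constant at $u_*$, we have $\cH_*u_*'=0$.

We work in two settings at once.
\begin{itemize}
\item[(L)] Functions on $\R$, with the inner product of $L^2(\R)$.
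\item[(Q)] For a fixed $\mathbf k\in\R^2$, functions of $(x,\theta)\in\R\times(\R/2\pi\Z)^2$ with $g(x+P,\theta)=g(x,\theta+P\mathbf k)$. The inner product is the average over $0<x<P$ and $\theta$. Operators act in $x$, with $\theta$ as a parameter.
\end{itemize}
The first space is a direct integral of spaces of Bloch waves. The second is a direct sum of such spaces, because the coefficient of $e^{im\cdot\theta}$ has exponent $m\cdot\mathbf k$. In both settings, and on Bloch waves, $H^s$ is defined by the multiplier $(1-\partial_x^2)^{s/2}$, and $\Pi_R$ is the projection onto wave numbers in $[-R,R]$. Let
\[
X^j=H^{1+3j/2}\times H^{-1/2+3j/2},\qquad Y^j=(X^{-j})^*=H^{-1+3j/2}\times H^{1/2+3j/2},
\]
so that $J:Y^j\to X^{j-1}$. We write $\|\cdot\|_j$ for the norm of $X^j$ and $\|\cdot\|$ for that of $L^2$.

Let $\chi_{x_0}(x)=\operatorname{sech}(a(x-x_0))$ for a small $a>0$. By Plancherel's theorem,
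\begin{equation}\label{window}
\|g\|_{H^s}^2\asymp\int\|\chi_{x_0}g\|^2_{H^s(\R)} ,
\end{equation}
where the integral is over $x_0\in\R$ in (L), and over $0<x_0<P$ and $\theta$ in (Q).

\begin{lemma}[Locality]\label{l:local}
For some $a,r_0>0$, the following hold uniformly for $x_0\in\R$ and $\|u\|_{C^{10}}\le r_0$.
\begin{itemize}
\item[(a)] For $j=0,1,2$ and $r\ge0$,
\[
\|\chi_{x_0}\cH^{(r)}(u)(g_1,\dots,g_r)v\|_{Y^j(\R)}\le C_r\|\chi_{x_0}v\|_{X^j(\R)}\prod_i\|g_i\|_{C^{10}} .
\]
\item[(b)] For $\cG=F$ or $\Phi$, for $r\ge1$ and $q\geq0$,
\[
|\cG^{(r)}(u)(g_1,\dots,g_r)(x_0)|\le C_{r,q}\prod_i\ \sup_{x\in\R,\ l\le10}\frac{|\partial_x^lg_i(x)|}{(1+|x-x_0|)^q}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The substitution $y=(1+\eta)\tilde y$ turns the problem for $\Psi$ into one in divergence form on $\R\times(0,1)$. It has Dirichlet data $0$ below and conormal data $w$ above. Its coefficient matrix is holomorphic in $\eta$ and is $I+O(r_0)$ in $C^9$. For $\eta=0$, the problem with general data is uniquely solvable in $H^l$ for $1\le l\le10$, in the weak sense if $l=1$. Conjugation by $\chi_{x_0}$ perturbs it by $O(a)$.

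A Neumann series and interpolation show that $K(\eta)$ is bounded from $\chi_{x_0}^{-1}H^s$ to $\chi_{x_0}^{-1}H^{s+1}$ for $-\frac12\le s\le\frac{17}2$, holomorphically for $\eta$ in a complex ball of $C^{10}$. Taking the supremum over $x_0$, we see that $u\mapsto(V,B)\in C^7$ is holomorphic. Now (a) follows from \eqref{hess} and Cauchy's estimates.

The same bounds, with Sobolev embedding and the symmetry of $\cG^{(r)}$, give
\[
|\cG^{(r)}(u)(g_1,\dots,g_r)(x_0)|\le C\|\chi_{x_0}g_i\|_{H^4(\R)}\prod_{l\ne i}\|g_l\|_{C^{10}}\qquad\text{for each }i.
\]
Split each $g_i$ into pieces supported near the integers $n_i$. A product of pieces gains the factor $\min_ie^{-a|n_i-x_0|}\le\prod_ie^{-a|n_i-x_0|/r}$. Summation proves (b), and also defines its left side for arguments of polynomial growth.
\end{proof}

Since $\cG$ commutes with translations, the chain rule turns (b) into bounds for all $x$-derivatives. By Green's formula, $K(\eta)$ and $\cH(u)$ are symmetric in both settings. So (a), \eqref{window} and duality show that $\cH(u)$ and its derivatives map $X^j$ to $Y^j$ for $|j|\le2$. In particular,
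\begin{equation}\label{tame}
\|F^{(r+1)}(u)(v,g_1,\dots,g_r)\|_{j-1}\le C_r\|v\|_j\prod_i\|g_i\|_{C^{10}},\qquad |j|\le2 .
\end{equation}
The same Neumann series shows that $e^{-i\mu x}L_\mu e^{i\mu x}:X^j\to X^{j-1}$ is analytic in $(\mu,\eps,\beta)$, and likewise for $\cH_*$.

\subsection{The spectrum at zero amplitude}
The Fourier multiplier $F'(0)$ has the eigenfunctions
\begin{equation}\label{modes}
\hat e=(1,\,\omega\coth k)e^{ikx},\qquad\omega=\pm W(k),\qquad F'(0)\hat e=-i\Omega\hat e,\quad\Omega=\omega-ck .
\end{equation}
It is elliptic of order $3/2$ on the scale $X^j$. After decreasing $r_0$, \eqref{tame} therefore gives
\begin{equation}\label{elliptic}
\|v\|_1\le C\big(\|\Pi_RF'(u)v\|_0+\|v\|_0\big)\qquad\text{if }v=\Pi_Rv,\quad R\le\infty .
\end{equation}
Likewise $L_\mu$ has compact resolvent, mapping $X^{j-1}$ to $X^j$. Difference quotients in \eqref{elliptic} show that $g$ is smooth whenever $(L_\mu-\lambda)g$ is smooth.

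The linearized flow conserves the energy $\langle\cH_*v,v\rangle$. On Bloch waves with $\mu\notin\kappa\Z$, it also conserves the action $\mathfrak a(v)=-i\langle J^{-1}v,v\rangle$. For the modes \eqref{modes},
\begin{equation}\label{krein}
\mathfrak a(\hat e)=2\omega k^{-1}\coth k,\qquad\langle\cH(0)\hat e,\hat e\rangle=\Omega\,\mathfrak a(\hat e).
\end{equation}
The Krein signature of a mode is thus the sign of $\omega$.

\section{Resonances}\label{s:res}

\subsection{The resonance curve}
Let $\eps=0$, and consider four modes $\hat e_0,\dots,\hat e_3$ with
\[
k_0=-\kappa,\quad k_3=\kappa-k_1-k_2,\qquad\omega_j=W(k_j)\ \ (j=0,1,2),\quad\omega_3=-W(k_3).
\]
They are resonant if $\sum\omega_j=0$, that is, if
\begin{equation}\label{curve}
W(k_1)+W(k_2)+W(k_1+k_2-\kappa)=W(\kappa).
\end{equation}
As a function of $k_2$, the left side has positive derivative and range $\R$. Hence \eqref{curve} defines $k_2$ as a real-analytic function of $k_1$ on the whole real line.

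If $0<k_1<\kappa$, then \eqref{super} gives $k_2>\kappa-k_1$, so that
\begin{equation}\label{positive}
k_1,k_2>0>k_3,\qquad\omega_1,\omega_2,\omega_3>0 .
\end{equation}
In terms of $d=k_1+k_2$, equation \eqref{curve} reads
\begin{equation}\label{d}
\omega_1+\omega_2=W(k_1)-W(k_1-d)=W(\kappa)+W(\kappa-d).
\end{equation}
Thus $0<d<\kappa$ for large $k_1$, and $d=O(k_1^{-1/2})$ as $k_1\to\infty$. In particular, $d$ is not constant.

\begin{lemma}[No other identical resonance]\label{l:ident}
Let $(m_1,m_2,n)\in\Z^3$ with $(m_1,m_2)\ne0$. Suppose that
\[
(m_1\omega_1+m_2\omega_2+nW(\kappa))^2=W(m_1k_1+m_2k_2+n\kappa)^2
\]
for all $k_1$ in some interval. Then $\pm(m_1,m_2,n)$ is $(1,0,0)$, $(0,1,0)$ or $(-1,-1,1)$.
\end{lemma}

\begin{proof}
By analyticity the identity holds for all $k_1$. With $p=m_1-m_2$ and $q=m_2$, it reads
\[
\big(pW(k_1)+q(\omega_1+\omega_2)+nW(\kappa)\big)^2=W(pk_1+qd+n\kappa)^2 .
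\]
Letting $k_1\to\infty$ gives $p^2=|p|^3$. By symmetry we may take $p=1$ or $p=0$.

If $p=1$, then $W(k_1+qd+n\kappa)-W(k_1)$ stays bounded as $k_1\to\infty$, so $n=0$. By \eqref{d}, the points of the graph of $W$ over $k_1-d$, $k_1$ and $k_1+qd$ are then collinear. Since $W$ is strictly convex for large $k$, we get $q=0$ or $q=-1$.

If $p=0$, then $((q+n)W(\kappa)+qW(\kappa-d))^2=W(n\kappa+qd)^2$ for $d$ in an interval, and hence for all real $d$. Letting $d\to-\infty$ gives $|q|=1$, say $q=-1$, and then $W(n\kappa-d)-W(\kappa-d)=(1-n)W(\kappa)$. Since $W$ increases, $n=1$.
\end{proof}

\subsection{The interaction coefficient}
Let $\hat e_{0j}$ be the wave forced by $\hat e_0$ and $\hat e_j$, namely the solution with wave number $k_0+k_j$ of
\[
(F'(0)+i(\omega_j-c_0k_j))\hat e_{0j}=-F''(0)(\hat e_0,\hat e_j).
\]
Let $H'''$ and $H''''$ be the derivatives at $0$ of the Hamiltonian per unit length, and define
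\begin{equation}\label{T}
\cT=H''''(\hat e_0,\hat e_1,\hat e_2,\hat e_3)+H'''(\hat e_{01},\hat e_2,\hat e_3)+H'''(\hat e_1,\hat e_{02},\hat e_3)+H'''(\hat e_1,\hat e_2,\hat e_{03}).
\end{equation}

\begin{lemma}[The coefficient at infinity]\label{l:T}
Along the curve \eqref{curve}, $\cT$ is a meromorphic function of $k_1\in\R$, and
\[
\cT=-3\beta\kappa^2k_1^2+o(k_1^2)\qquad\text{as }k_1\to\infty .
\]
In particular, its zeros are isolated.
\end{lemma}

\begin{proof}
Write $w=\xi_x$, and let $G$ be the multiplier with symbol $k\tanh k$. The cubic and quartic parts of the Hamiltonian are \cite{CrS}
\[
\frac12\int\eta\big(\xi_x^2-(G\xi)^2\big)\qquad\text{and}\qquad
\frac12\int\big(\eta\,G\xi\;G(\eta\, G\xi)+\eta^2\xi_{xx}G\xi\big)-\frac\beta8\int\eta_x^4 .
\]
On $\hat e_j$, the amplitudes of $\eta$, $\xi_x$ and $G\xi$ are $1$, $a_j:=\omega_j\coth k_j$ and $-i\omega_j$.

There are three ways to split the four modes into a pair $\{i,j\}$ and its complement. For each, put
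\[
k=k_i+k_j,\quad\omega=\omega_i+\omega_j,\quad G=k\tanh k,\quad p=a_ia_j+\omega_i\omega_j,\quad q=k(a_i+a_j)-\omega G .
\]
Let $p',q'$ be the same quantities for the complement. The pair forces a wave with $(\eta,\xi)=(\eta^\circ,-i\xi^\circ)e^{ikx}$, where
\[
\omega\eta^\circ=G\xi^\circ+q,\qquad\omega\xi^\circ=(1+\beta k^2)\eta^\circ+p .
\]
Its contribution to \eqref{T} is
\[
\mathcal X=\eta^\circ p'-\xi^\circ q'=\frac{Gpp'+\omega(qp'-pq')-(1+\beta k^2)qq'}{\omega^2-W(k)^2},
\]
which is unchanged when the two pairs are exchanged. Adding the quartic terms, we obtain
\begin{equation}\label{Tformula}
\cT=\sum_{\text{splittings}}\mathcal X+\Big[\sum_{\text{splittings}}G\omega^2-\sum_{j=0}^3k_j\omega_j^2\coth k_j\Big]-3\beta k_0k_1k_2k_3 .
\end{equation}

Let $k_1=\lambda\to\infty$. Then $k_2\sim-\lambda$, $k_3\to\kappa$ and $\omega_1\sim-\omega_2\sim\beta^{1/2}\lambda^{3/2}$. Up to exponentially small errors, $a_1=\omega_1$ and $a_2=-\omega_2$.

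For the pair $\{1,2\}$, we have $k=d=O(\lambda^{-1/2})$, $p=O(1)$, $q=O(\lambda)$ and $p',q'=O(1)$. The denominator tends to $4W(\kappa)^2$. Hence $\mathcal X=O(\lambda)$.

For the pair $\{1,j\}$, where $\{j,l\}=\{0,3\}$, we have, up to exponentially small errors,
\[
p=\omega_1(a_j+\omega_j),\quad q=k(a_j-\omega_j),\quad p'=-\omega_2(a_l-\omega_l),\quad q'=-k(a_l+\omega_l).
\]
The numerator of $\mathcal X$ is therefore $4\beta a_0a_3\lambda^4+o(\lambda^4)$, and the denominator is $-3\beta k_j\lambda^2+o(\lambda^2)$. Since $1/k_0+1/k_3\to0$, these two splittings together contribute $o(\lambda^2)$.

Up to $O(1)$, the bracket in \eqref{Tformula} is minus the second difference of the polynomial $k\omega^2$ at $(k_1,\omega_1)$, with the bounded increments $(k_0,\omega_0)$ and $(k_3,\omega_3)$. It is thus $O(\lambda^{3/2})$. The last term in \eqref{Tformula} is $-3\beta\kappa^2\lambda^2+o(\lambda^2)$.

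Finally, all numerators and denominators are analytic on $\R$, and we have seen that no denominator vanishes identically.
\end{proof}

\begin{remark*}
Formula \eqref{Tformula} holds for any resonant quartet, which allows a check. Take $\beta=0$ and replace $\tanh k$ by $\operatorname{sgn}k$. The quartet $(k,\omega)=(-4,-2),(-4,-2),(9,3),(-1,1)$ gives $64+25+25-114=0$, the cancellation discovered by Dyachenko and Zakharov \cite{DZ}.
\end{remark*}

\subsection{Explosive triads of the wave}
Let $\mathsf H=\{\pm(1,0),\pm(0,1),\pm(1,1)\}\subset\Z^2$.

\begin{proposition}[Explosive triads]\label{p:triad}
For every sufficiently small $\eps\ne0$, there are real numbers $k_j,\Omega_j$ and Bloch waves $e_j$ of exponent $k_j$, $j=1,2,3$, with the following properties. We write $\mathbf k=(k_1,k_2)$ and $\boldsymbol\Omega=(\Omega_1,\Omega_2)$.
\begin{itemize}
\item[(T1)] $-i\Omega_j$ is a simple eigenvalue of $L_{k_j}$. Its eigenfunction $e_j$ has $\mathfrak a(e_j)=1$ and a nonzero first component.
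\item[(T2)] $\sum k_j=\kappa$ and $\sum\Omega_j=0$. The numbers $0,\pm k_1,\pm k_2,\pm k_3$ are distinct modulo $\kappa$.
\item[(T3)] $\Gamma:=\av\big(\cH'(u_*)(e_1)e_2\cdot e_3\big)\ne0$.
\item[(T4)] $L_{m\cdot\mathbf k}+im\cdot\boldsymbol\Omega$ is invertible for every $m\in\Z^2\setminus(\mathsf H\cup\{0\})$.
\end{itemize}
\end{proposition}

\begin{proof}
At $\eps=0$ take $\Omega_j=\omega_j-c_0k_j$ on the curve \eqref{curve}. By \eqref{modes}, $-im\cdot\boldsymbol\Omega$ is an eigenvalue of $L_{m\cdot\mathbf k}$ exactly when the equation in Lemma \ref{l:ident} holds for some $n$. For given $m$, only finitely many $n$ can occur on a compact set of $k_1$. By Lemmas \ref{l:ident} and \ref{l:T}, there is thus a compact interval $I\subset(0,\kappa)$ of values of $k_1$ on which the three eigenvalues are simple and $\cT$ is finite and nonzero. None of the functions $k_j$ and $k_i\pm k_j$, $i\ne j$, is constant, so we may also arrange (T2).

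The simple eigenvalues and their eigenfunctions continue analytically in the exponent and in $\eps$. The actions stay positive, by \eqref{krein} and \eqref{positive}, so the eigenvalues stay imaginary. At $\eps=0$ we have $\partial_{k_2}\sum\Omega_j=W'(k_2)+W'(k_3)>0$. The implicit function theorem gives an analytic function $k_2(k_1,\eps)$, $k_1\in I$, for which (T1) and (T2) hold.

Before normalization, \eqref{stokes} gives $e_j=\hat e_j+\eps\hat e_{0j}+\eps\tilde e_j+O(\eps^2)$, where $\tilde e_j$ has wave number $k_j+\kappa$. Only terms of total wave number zero survive the average. Hence $\Gamma$ is a positive multiple of $\eps\cT+O(\eps^2)$, and (T3) follows.

It remains to choose $k_1\in I$ so that (T4) holds. By the analytic Fredholm theorem, the set of $k_1\in I$ where it fails for a given $m$ is either finite or all of $I$. It suffices to exclude the second case for every $m$. For each single $m$, Lemma \ref{l:ident} and continuity do so when $\eps$ is small. We therefore need only bound $|m|$ in the second case, independently of $\eps$. In the rest of the proof, constants do not depend on $\eps$.

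Let $\mathbf n\in\R^2$ be a unit vector and let $\eps=0$. If $\mathbf n\cdot\mathbf k$ or $\mathbf n\cdot\boldsymbol\Omega$ were constant, the limit $k_1\to\infty$ would give $\mathbf n_1=\mathbf n_2$. Then $k_3$ or $\Omega_3=-W(k_3)-c_0k_3$ would be constant, which is false. By compactness of the circle, there is $b>0$ with the following property. For every $\mathbf n$ and every small $\eps$, the derivatives of $\mathbf n\cdot\mathbf k$ and $\mathbf n\cdot\boldsymbol\Omega$ both exceed $b$ in modulus on some subinterval of $I$ of length $b$.

Take $\mathbf n=m/|m|$. On that subinterval, $m\cdot\mathbf k$ meets $\kappa\Z$ at least $b^2|m|/\kappa-1$ times, and the corresponding values of $m\cdot\boldsymbol\Omega$ are distinct. In the second case, $L_0$ thus has that many eigenvalues of modulus at most $C|m|$. But $(1-L_0)^{-1}$ maps $X^0$ boundedly to $X^1$, so its $j$th singular value is $O(j^{-3/2})$. By Weyl's inequality, $L_0$ has only $O(|m|^{2/3})$ such eigenvalues. Hence $|m|\le C$.
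\end{proof}

\section{Linear stability}\label{s:lin}

In either setting, define the phase of a perturbation and the modulated seminorms by
\[
\Lambda v=\frac{\Pi_{\kappa/4}(v\cdot u_*')}{\av|u_*'|^2},\qquad
|v|_j^2=\|\partial_x\Lambda v\|^2+\|v-(\Lambda v)u_*'\|_j^2 .
\]
Note that $\Lambda(\psi u_*')=\psi$ if $\psi=\Pi_{\kappa/4}\psi$, and that $\|\Lambda v\|\le C\|v\|_{-2}$.

For small $\mu$, let $\mathcal E_\mu$ be the spectral subspace of $L_\mu$ for its four eigenvalues near $0$. Linearizing \eqref{cons} gives
\begin{equation}\label{lincons}
\rho'(u_*)Lv=-\partial_x\big(\Phi'(u_*)v\big).
\end{equation}

\begin{lemma}[Periodic perturbations]\label{l:zero}
The map $v\mapsto\av(\rho'(u_*)v)$ takes $\mathcal E_0$ onto $\C^3$, with kernel $\C u_*'$. If $h$ is smooth and periodic with $\av(\rho'(u_*)h)=0$, then there is a smooth periodic $g$ with $Lg-h\in\C u_*'$, and $\av(\rho'(u_*)g)\in\C^3$ may be prescribed.
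\end{lemma}

\begin{proof}
The three functionals are independent, because $u_*$ is not constant, and they vanish on $u_*'$. By \eqref{lincons}, they vanish on the range of $L_0$, and so on the spectral complement of $\mathcal E_0$. This proves the first claim. It follows that $L\mathcal E_0$ and the $\mathcal E_0$-component of $h$ lie in $\C u_*'$. Now invert $L_0$ on the complement and add a suitable element of $\mathcal E_0$.
\end{proof}

\begin{lemma}[Long modulations]\label{l:long}
For $\mu$ in a neighborhood of $0$ independent of $\eps$, there is a conserved Hermitian form on $\mathcal E_\mu$ that is equivalent to $|v|_0^2$, uniformly in $\mu$.
\end{lemma}

\begin{proof}
Fix $\eps\ne0$. By Lemma \ref{l:zero}, the quantities $\psi=e^{-i\mu x}\Lambda v$ and $p=\av(e^{-i\mu x}\rho'(u_*)v)$ are coordinates on $\mathcal E_\mu$ for small $\mu$. The vector with $(\psi,p)=(1,0)$ is $e^{i\mu x}u_*'+O(\mu)$. Hence $|v|_0\asymp|\mu\psi|+|p|$.

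Along the flow we have $\dot\psi=O(|\mu\psi|+|p|)$, because $Lu_*'=0$. By \eqref{lincons},
\[
\dot p=-i\mu\av(e^{-i\mu x}\Phi'(u_*)v)=\mu\,O(|\mu\psi|+|p|),
\]
because $\Phi'(u_*)u_*'$ is a derivative. In the coordinates $(i\mu\psi,p)$, the operator $L$ is therefore $-i\mu\mathsf A(\mu)$, with $\mathsf A$ analytic at $\mu=0$.

Consider the polynomial $\det(\zeta-i\mu^{-1}L|_{\mathcal E_\mu})$. Its coefficients are analytic functions of $(\mu,\eps)$ divided by powers of $\mu$. They have no pole for any $\eps\neq0$, so they are analytic at $(0,0)$. They are real, because the spectrum of $L_\mu$ is symmetric under $\lambda\mapsto-\bar\lambda$. They are even in $\mu$ by complex conjugation, and even in $\eps$ by the shift of half a period. At $\eps=0$ the roots are
\[
\pm\frac{W(\mu)}\mu-c_0\qquad\text{and}\qquad\frac{W(\kappa\pm\mu)-W(\kappa)}{\pm\mu}-c_0 .
\]
Since $W'(\kappa)>1$, the first two stay simple and real. By Proposition \ref{p:known} and evenness, the squared difference of the other two is
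\[
W''(\kappa)^2\mu^2+A\eps^2+O\big((\mu^2+\eps^2)^2\big),\qquad A>0 .
\]
So all four roots are real and simple for small $(\mu,\eps)\ne(0,0)$. Take the sum of the squared moduli of the coordinates in a continuous eigenbasis: of $\mathsf A(\mu)$ near $\mu=0$, and of $L|_{\mathcal E_\mu}$ elsewhere.
\end{proof}

\begin{theorem}[Linear stability]\label{t:lin}
Let $(\beta,\kappa)\in\cS$ and let $\eps\ne0$ be sufficiently small. In either setting there is a Hermitian form
\[
\cQ(v,v)=\langle\cH_*z,z\rangle+\cR(v,v),\qquad z=v-(\Lambda v)u_*',
\]
such that
\[
\cQ(v,v)\asymp|v|_0^2,\qquad|\cR(v,v')|\le C|v|_{-2}|v'|_{-2},\qquad\re\cQ(Lv,v)=0\quad\text{for }v\in X^1 .
\]
The constants do not depend on $\mathbf k$. In particular, solutions of $v_t=Lv$ in $X^1$ satisfy $|v(t)|_0\le C|v(0)|_0$ for all $t\in\R$.
\end{theorem}

\begin{proof}
It suffices to construct $\cQ$ on Bloch waves of each exponent $\mu\in[-\kappa/2,\kappa/2]$, piecewise continuously in $\mu$ and with uniform constants. By compactness, we may work in a neighborhood of a given $\mu_0$ that is independent of $\eps$. If $\mu_0\ne0$, we keep it away from $0$, so that $|\cdot|_j\asymp\|\cdot\|_j$.

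Put $q_\mu=e^{i\mu x}u_*'$. Then $\cH_*q_\mu=O(\mu)$ in $Y^2$. The number $\langle\cH_*q_\mu,q_\mu\rangle$ is even in $\mu$, and hence $O(\mu^2)$. Thus $\langle\cH_*v,v\rangle-\langle\cH_*z,z\rangle$ is bounded by $C|v|_{-2}^2$.

At $(\mu,\eps)=(\mu_0,0)$, take the distinct eigenvalues $\lambda_i$ in a large disk. Let $\mathsf P_i$ be the continuations of their Riesz projections to nearby $(\mu,\eps)$. They map $X^{-2}$ to $X^1$. At $(\mu_0,0)$, the range of $1-\sum\mathsf P_i$ contains only large wave numbers, where $\cH(0)$ is coercive in $X^0$. By continuity, $\cH_*$ is coercive on that range nearby.

Suppose $(\mu_0,\lambda_i)\ne(0,0)$. Two modes \eqref{modes} with eigenvalue $\lambda_i$, wave numbers $k$ and $k-N\kappa$, and frequencies $\omega>0>\omega'$ would solve the equation in (S1) nontrivially. So all modes in this eigenspace have the same signature. By \eqref{krein}, the energy is definite on it if $\lambda_i\ne0$, and the action is definite on it if $\mu_0\neq0$. Definiteness persists, so there is a conserved positive definite form $\cQ_i$ on the range of $\mathsf P_i$. If $(\mu_0,\lambda_i)=(0,0)$, let $\cQ_i$ be the form of Lemma \ref{l:long}.

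In all cases,
\[
C^{-1}|\mathsf P_iv|_0^2\le\cQ_i(\mathsf P_iv,\mathsf P_iv)\le C|v|_{-2}^2 .
\]
For $\mu_0=0$, the upper bound holds because $\mathsf P_iq_\mu$ is $q_\mu+O(\mu)$ if $\lambda_i=0$, and is $O(\mu)$ otherwise. Define
\[
\cQ(v,v)=\langle\cH_*v,v\rangle+M\sum_i\cQ_i(\mathsf P_iv,\mathsf P_iv).
\]
This form is conserved and has the required structure. Since
\[
\langle\cH_*v,v\rangle\ge C^{-1}\Big\|v-\sum\mathsf P_iv\Big\|_0^2-C\sum|\mathsf P_iv|_0^2,
\]
it is equivalent to $|v|_0^2$ when $M$ is large.
\end{proof}

\section{From approximate to exact solutions}\label{s:shadow}

In this section time is negative, and we work in either setting. We write $\Res(u)=u_t-F(u)$.

\subsection{The linearized flow near the wave}
Suppose that $u$ is real and that, for $-T\le t\le-t_0$,
\begin{equation}\label{near}
\|u-u_*\|_{C^{10}}+\|u_t\|_{C^{10}}\le C_0/|t|,\qquad\|\Res(u)\|_{C^3}\le t^{-2}.
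\end{equation}
For large $t_0$, the map $\psi\mapsto\Lambda(\psi u_x)$ is close to the identity on the range of $\Pi_{\kappa/4}$. So each $v$ decomposes uniquely as
\[
v=\psi u_x+z,\qquad\psi=\Pi_{\kappa/4}\psi,\qquad\Lambda z=0 .
\]
Put $[v]=\|\psi\|/|t|+\|\psi_x\|+\|z\|_0$. Then
\begin{equation}\label{compare}
\|v\|_0\le C|t|\,[v]\qquad\text{and}\qquad\|v\|_0\le C([v]+\|v\|_{-1}).
\end{equation}

\begin{lemma}[Algebraic growth]\label{l:alg}
Assume \eqref{near}, with $t_0$ large in terms of $C_0$, and let $R\ge T^2$. There is a quadratic form $E(t;v)\asymp[v]^2$ such that every solution $v=\Pi_Rv$ of $v_t=\Pi_RF'(u)v+g$ satisfies
\[
\frac{dE}{dt}\le C[v]\Big(\frac{[v]}{|t|}+\|g\|_0\Big).
\]
The constants depend only on the wave and on $C_0$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be bounded from $\chi_{x_0}^{-1}X^1$ to $\chi_{x_0}^{-1}X^0$, with norm at most $1$ for every $x_0$. Then
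\begin{equation}\label{comm}
\|[\mathcal A,\psi]h\|_0\le C\|h\|_{C^3}\|\psi_x\|\qquad\text{if }\psi=\Pi_{\kappa/4}\psi .
\end{equation}
Indeed, we may replace $\psi$ by $\psi-\psi(x_0)$ in the commutator. Its $\chi_{x_0}$-weighted norm is then at most $C\|h\|_{C^3}\|\chi_{x_0}(\psi-\psi(x_0))\|_{H^3(\R)}$. Now use \eqref{window} and $\|\psi(\cdot+x)-\psi\|\le|x|\,\|\psi_x\|$.

Let $\delta=[v]/|t|+\|g\|_0$ and $g_R=(1-\Pi_R)F'(u)v$. By \eqref{tame} and \eqref{compare},
\begin{equation}\label{gR}
\|g_R\|_{-2}\le CR^{-3/2}\|v\|_0\le C[v]/t^2 .
\end{equation}
Since $F'(u)u_x=\partial_xF(u)$ and $L(\psi u_*')=[L,\psi]u_*'$, we have
\[
z_t=F'(u)z+L(\psi u_*')-\psi_tu_*'+h_1+g-g_R,
\]
where
\[
h_1=[F'(u),\psi]u_x-[L,\psi]u_*'-\psi_t(u_x-u_*')-\psi\,\partial_x\Res(u).
\]
By Lemma \ref{l:local}, \eqref{near} and \eqref{comm}, $\|h_1\|_0\le C([v]+\|\psi_t\|)/|t|$.

The function $\tilde v=\psi u_*'+z$ has phase $\psi$, and it solves
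\[
\tilde v_t=L\tilde v+h_2,\qquad h_2=(F'(u)-L)z+h_1+g-g_R .
\]
Hence $\psi_t=\Lambda L\tilde v+\Lambda h_2$, where $\|\Lambda L\tilde v\|\le C[v]$. For large $t_0$ we absorb the term $\|\psi_t\|/|t|$ and obtain $\|h_1\|_0+\|h_2\|_{-2}\le C\delta$. Therefore
\[
z_t=F'(u)z+h_0+h_3-g_R,\qquad h_0=L(\psi u_*')-(\Lambda L\tilde v)u_*',
\]
with $\|h_0\|_0\le C[v]$ and $\|h_3\|_0\le C\delta$.

Define
\[
E=\langle\cH(u)z,z\rangle+\cR(\tilde v,\tilde v)+\|\psi\|^2/t^2 .
\]
By Theorem \ref{t:lin}, $E\asymp[v]^2$. Since $J$ and $(1-\Pi_R)J$ are skew, we have $\re\langle\cH(u)z,F'(u)z\rangle=0$ and $\re\langle\cH(u)v,g_R\rangle=0$. The latter identity and \eqref{gR} give
\[
|\re\langle\cH(u)z,g_R\rangle|\le C\|\psi u_x\|_2\|g_R\|_{-2}\le C[v]^2/|t| .
\]
The operators $\partial_t\cH(u)$ and $\cH(u)-\cH_*$ are $O(1/|t|)$ from $X^0$ to $Y^0$. Altogether,
\[
\tfrac12\dot E=\re\langle\cH_*z,h_0\rangle+\re\cR(L\tilde v,\tilde v)+O([v]\delta).
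\]
Finally, $L\tilde v-(\Lambda L\tilde v)u_*'=Lz+h_0$ and $\re\langle\cH_*z,Lz\rangle=0$. So the first two terms add up to $\re\cQ(L\tilde v,\tilde v)=0$.
\end{proof}

\subsection{The nonlinear estimate}
Let $Z^\alpha$ denote derivatives in $(t,x,\theta)$, where $\theta$ is absent in setting (L). Call $\alpha$ \emph{tangential} if it contains no $x$-derivative.

\begin{proposition}[Shadowing]\label{p:shadow}
Let $n\ge30$ and $C_0>0$. For every sufficiently large $N$, there is $t_0$ with the following property. Suppose that $T>t_1\ge t_0$, and that a real function $u_a$ satisfies
\[
|Z^\alpha(u_a-u_*)|\le C_0/|t|\quad(|\alpha|\le n+20),\qquad
\|Z^\alpha\Res(u_a)\|\le|t|^{-N}\quad(|\alpha|\le n+1)
\]
on $[-T-1,-t_1]$. Then \eqref{ham} has a solution $u$ on $[-T,-t_1]$ with
\[
\|Z^\alpha(u-u_a)\|\le|t|^{-N/2}\qquad(|\alpha|\le n-1).
\]
\end{proposition}

\begin{proof}
Let $\vartheta(t)$ be a smooth cutoff that vanishes near $-T-1$ and equals $1$ for $t\ge-T$. For $R\ge(T+1)^2$, solve
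\begin{equation}\label{galerkin}
v_t=\Pi_R\big(F(u_a+v)-F(u_a)-\vartheta\Res(u_a)\big),\qquad v(-T-1)=0 .
\end{equation}
By \eqref{tame} and Sobolev embedding, this is a locally Lipschitz ordinary differential equation for functions $v=\Pi_Rv$ with $n$ derivatives in $L^2$. Its solution vanishes near the initial time. Put $u=u_a+v$ and
\[
\cN_l'=\sum_{|\alpha|<l}\|Z^\alpha v\|_1,\qquad
\cN_l=\cN_l'+\sum_{|\alpha|\le l}\|Z^\alpha v\|_0,\qquad\cN_{-1}=0 .
\]
We make the bootstrap assumption $\cN_n\le|t|^{-N/2}$. Sobolev embedding gives $\|Z^\alpha v\|_{C^{10}}\le C\cN_n$ for $|\alpha|\le n/2$. Thus \eqref{near} holds, with a constant that depends only on $C_0$. The constants below depend only on the wave, $n$ and $C_0$.

For $|\alpha|=l\le n$, differentiating \eqref{galerkin} gives
\begin{equation}\label{diff}
\partial_tZ^\alpha v=\Pi_R\big(F'(u)Z^\alpha v+g_\alpha\big).
\end{equation}
Apart from the residual, $g_\alpha$ is a sum of integrals of terms $F^{(r)}(u_a+\lambda v)(\cdots)$, with $r\ge2$ and $0\le\lambda\le1$. Their arguments are functions $Z^{\alpha'}u_a$ with $0\ne\alpha'\le\alpha$, and at least one function $Z^{\alpha'}v$ with $|\alpha'|\le\max(l-1,0)$. For $l=0$ both arguments are $v$.

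Apply \eqref{tame}, placing the highest derivative of $v$ in $X^1$. Terms with two or more factors of $v$ are $O(\cN_n^2)$. Tangential derivatives annihilate $u_*$. Hence
\begin{equation}\label{galpha}
\|g_\alpha\|_0\le C|t|^{-N}+\begin{cases}C\cN_l'/|t|&\text{if $\alpha$ is tangential},\\ C\cN_l'&\text{in general.}\end{cases}
\end{equation}

Let $m_l^2$ be the sum of $E(t;Z^\alpha v)$ over tangential $\alpha$ with $|\alpha|=l$. We claim that
\begin{equation}\label{ell}
\cN_l'\le C(m_l+\cN_{l-1}+|t|^{-N}),\qquad\cN_l\le C(|t|m_l+\cN_{l-1}+|t|^{-N}).
\end{equation}
Indeed, for $|\alpha|=l-1$, the estimates \eqref{elliptic}, \eqref{diff} and \eqref{galpha} give
\[
\|Z^\alpha v\|_1\le C(\|\partial_tZ^\alpha v\|_0+\cN_{l-1}+|t|^{-N}),\qquad
\|\partial_tZ^\alpha v\|_{-1}\le C(\cN_{l-1}+|t|^{-N}).
\]
If $\alpha$ is tangential, we bound $\|\partial_tZ^\alpha v\|_0$ by the second inequality in \eqref{compare}. Otherwise $\partial_tZ^\alpha=\partial_xZ^{\alpha'}$ with $|\alpha'|=l-1$. Interpolation then bounds $\|\partial_xZ^{\alpha'}v\|_0$ by an arbitrarily small multiple of $\cN'_l$, plus $C\cN_{l-1}$. Summing over $\alpha$ proves the first claim. The second follows from it and the first inequality in \eqref{compare}.

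Lemma \ref{l:alg}, \eqref{galpha} and \eqref{ell} now yield
\[
\dot m_l\le C_1\big(m_l/|t|+\cN_{l-1}/|t|+|t|^{-N}\big),\qquad0\le l\le n,
\]
with $C_1$ independent of $N$. Let $N>C_1+2n+4$. If $\cN_{l-1}\le C|t|^{l+1-N}$, then
\[
m_l(t)\le C\int_{-\infty}^t\Big|\frac{t'}t\Big|^{C_1}|t'|^{l-N}\,dt'\le C|t|^{l+1-N},
\]
and so $\cN_l\le C|t|^{l+2-N}$. By induction, $\cN_n\le C|t|^{n+2-N}\le\frac12|t|^{-N/2}$ if $t_0$ is large. This closes the bootstrap, and $v$ exists up to time $-t_1$.

The bounds are uniform in $R$. As $R\to\infty$, a subsequence converges locally in $C^{n-4}$. By Lemma \ref{l:local}(b), we may pass to the limit in \eqref{galerkin}.
\end{proof}

\begin{remark*}
Such solutions are determined by their initial values. The difference $v$ of two of them solves $v_t=J\bar\cH v$, where $\bar\cH$ is an average of Hessians. Gronwall's inequality applies to $\langle\bar\cH v,v\rangle+C\|v\|_{-1}^2$, which is equivalent to $\|v\|_0^2$.
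\end{remark*}

\section{Expansion of the explosive solutions}\label{s:formal}

Fix a triad as in Proposition \ref{p:triad}. The coefficient $\Gamma$ is symmetric in $e_1,e_2,e_3$, because $\cH$ is a symmetric derivative. Rotating the phase of $e_1$, we arrange that $-i\bar\Gamma=|\Gamma|$. We seek a formal solution that blows up along a curve $t=f(x)$, and put
\[
\tau=f(x)-t,\qquad\mathfrak f_i=\tau^{i-1}f^{(i)}(x)\quad(i\ge1).
\]

\subsection{Formal series}
An \emph{amplitude of type $(n,j)$} is a linear combination of monomials
\[
\tau^{-n}(\log\tau)^p\prod_i\mathfrak f_i^{\,\alpha_i},\qquad\sum_ii\alpha_i=j .
\]
Here $\tau,f',f'',\dots$ are regarded as independent symbols. The operators $\partial_t$ and $\partial_x$ add $(1,0)$ and $(1,1)$ to the type, respectively. Every amplitude of type $(n+1,j)$ is the $t$-derivative of one of type $(n,j)$.

A \emph{carrier} is a function $e^{im\cdot(\theta-\boldsymbol\Omega t)}g(x)$, where $m\in\Z^2$ and $g$ is a smooth Bloch wave of exponent $m\cdot\mathbf k$. A \emph{series} is a real formal sum of products of amplitudes and carriers, with finitely many terms of each type. The operation $\av$ keeps the terms with $m=0$ and averages their carriers. It commutes with $\partial_t$ and $\partial_x$.

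Let $\cG=F$ or $\Phi$, and let $u-u_*$ be a series with $n\ge1$ in every term. We define the series $\cG(u)$ by Taylor expansion at $u_*$, together with the rule
\begin{equation}\label{gradient}
\begin{aligned}
&\cG^{(r)}(u_*)(b_1g_1,\dots,b_rg_r)(x)\\
&\qquad\sim\sum_{l_1,\dots,l_r\ge0}\ \prod_i\frac{\partial_x^{l_i}b_i(x)}{l_i!}\ \cG^{(r)}(u_*)\big((\cdot-x)^{l_1}g_1,\dots,(\cdot-x)^{l_r}g_r\big)(x)
\end{aligned}
\end{equation}
for amplitudes $b_i$ and carriers $g_i$. The last factor is a carrier, by Lemma \ref{l:local}(b) and translation invariance.

The rule is exact when the $b_i$ are polynomials in $x$, and this determines its coefficients. Hence \eqref{cons} remains true for series, and
\begin{equation}\label{charge}
\mathcal C(u):=\av\big(\rho'(u)\Res(u)\big)=\partial_t\av\rho(u)+\partial_x\av\Phi(u).
\end{equation}

Let $\cM$ be the operator $\partial_t-L$, acting on carriers only. With $\theta_3=-\theta_1-\theta_2$, put
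\[
\mathbf e_l=e^{i(\theta_l-\Omega_lt)}e_l,\qquad\mathcal K=\operatorname{span}\{u_*',\ \mathbf e_l,\ \bar{\mathbf e}_l:\ l=1,2,3\}.
\]
Every $\varphi\in\mathcal K$ satisfies
\begin{equation}\label{null}
\cM\varphi=0,\qquad\av(\rho'(u_*)\varphi)=\av(\Phi'(u_*)\varphi)=0,\qquad\cM\varphi_x=F''(u_*)(u_*',\varphi).
\end{equation}
The last identity is the $x$-derivative of the first.

By (T4), $\cM$ is invertible on carriers with $m\notin\mathsf H\cup\{0\}$. For a sum of carriers $h$, let $h_l$ be its part with the same $m$ as $\mathbf e_l$, and put $\pi_l(h)=-i\langle J^{-1}h_l,\mathbf e_l\rangle$. By (T1), $h_l$ lies in the range of $\cM$ if and only if $\pi_l(h)=0$. Moreover,
\begin{equation}\label{proj}
\pi_l(\mathbf e_l)=1,\qquad\pi_l\big(F''(u_*)(\bar{\mathbf e}_{l'},\bar{\mathbf e}_{l''})\big)=|\Gamma|\quad\text{if }\{l,l',l''\}=\{1,2,3\}.
\end{equation}
This is the origin of \eqref{twi}.

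\subsection{Construction and error bounds}

\begin{lemma}[Formal solution]\label{l:formal}
For every $M\geq2$, there is a finite series $u^M$ such that $\Res(u^M)$ has no terms of type $(n,j)$ with $n\le M$ and $j<M$, and none with $n\leq 1$. All terms of $u^M-u_*$ have $n\ge1$. Its part of type $(1,0)$ is $\tau^{-1}\varphi_1$, where
\begin{equation}\label{phi1}
\varphi_1=|\Gamma|^{-1}\sum_{l=1}^3(\mathbf e_l+\bar{\mathbf e}_l)+\psi_1u_*'
\end{equation}
and $\psi_1\in\R$ does not depend on $M$.
\end{lemma}

\begin{proof}
Disregard the types with $j\ge M$, and order the others lexicographically. Subscripts denote the part of a given type. We say that $u$ has property $\mathrm P(n,j)$ if $\Res(u)$ has no terms before type $(n+1,j)$, and $\mathcal C(u)$ has none before type $(n+2,j)$.

Start from $u=u_*+\tau^{-1}\varphi_1$ with $\psi_1=0$. By \eqref{charge} and \eqref{null}, it has property $\mathrm P(1,0)$. By \eqref{proj}, it also satisfies $\pi_l(\Res_{2,0})=0$.

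We pass from $\mathrm P(n,j)$ to the next property in three steps, in which $\tau^{-1}\varphi_1$ is the current part of type $(1,0)$. Each step adds terms of type $(n,j)$ with carriers in $\mathcal K$, or terms of type $(n+1,j)$. By \eqref{null}, such additions change $\Res$, $\av\rho$ and $\av\Phi$ only from type $(n+1,j)$ on. By \eqref{charge}, they preserve $\mathrm P(n,j)$, and they change $\mathcal C_{n+2,j}$ only through $\partial_t(\av\rho)_{n+1,j}$.

\emph{Step 1.} If $(n,j)\ne(1,0)$, add $\varphi=\sum(A_l\mathbf e_l+\bar A_l\bar{\mathbf e}_l)$, with $A_l$ of type $(n,j)$. Terms quadratic in $\varphi$ come after type $(n+1,j)$. So $\pi_l(\Res_{n+1,j})$ changes by
\[
-\partial_\tau A_l-\tau^{-1}\pi_l\big(F''(u_*)(\varphi_1,\varphi)\big).
\]
We require $\pi_l(\Res_{n+1,j})=0$. For each monomial in $f',f'',\dots$, this is a real-linear system with constant coefficients in the variable $\log\tau$. Its right side is a power of $\tau$ times a polynomial in $\log\tau$, and it has a solution of the same form.

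\emph{Step 2.} Add a term $\tilde\varphi$ of type $(n+1,j)$. It changes $\Res_{n+1,j}$ by $\cM\tilde\varphi$, and $\mathcal C_{n+2,j}$ by $\partial_t\av(\rho'(u_*)\tilde\varphi)$. By Step 1, we can cancel all terms of $\Res_{n+1,j}$ with $m\ne0$. For $m=0$, property $\mathrm P(n,j)$ gives
\[
\av(\rho'(u_*)\Res_{n+1,j})=\mathcal C_{n+1,j}=0 .
\]
So Lemma \ref{l:zero} lets us achieve both $\mathcal C_{n+2,j}=0$ and $\Res_{n+1,j}=b\,u_*'$, for some amplitude $b$.

\emph{Step 3.} Choose $\psi$ of type $(n,j)$ with $\psi_t=-b$, and add $\psi(u_*'+\tau^{-1}\partial_x\varphi_1)$. If $(n,j)=(1,0)$, add $\frac12\psi^2u_*''$ as well; in this case $\psi=\psi_1/\tau$ for a constant $\psi_1$. By the last identity in \eqref{null}, $\Res_{n+1,j}$ changes by exactly $\psi_tu_*'$, and so it vanishes. The carriers added to $\rho(u)$ in type $(n+1,j)$ are $x$-derivatives, so $\mathcal C_{n+2,j}$ remains zero.

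We reach $\mathrm P(M,0)$ after finitely many rounds. All terms with $n=1$ have carriers in $\mathcal K$, so $\Res$ has no terms with $n=1$.
\end{proof}

\begin{lemma}[Size of the residual]\label{l:resid}
Let $f\ge0$ be smooth, with $|f'|\le\gamma\le1$ and $|\mathfrak f_i|\le C_i\gamma^i$ for all $i$. If $-t$ is large enough, independently of $\gamma$, then for every $\alpha$,
\[
|Z^\alpha\Res(u^M)|\le C_\alpha(\tau^{-M}+\gamma^M\tau^{-1}).
\]
\end{lemma}

\begin{proof}
An amplitude of type $(n,j)$ is $O(\gamma^j\tau^{-n}\log^p\tau)$ for some $p$. This bounds each remaining term of the formal residual. Moreover,
\begin{equation}\label{slow}
\tau(t,x_0)\le(1+|x-x_0|)\,\tau(t,x).
\end{equation}
Stop the Taylor expansions of $F$, and of the amplitudes in \eqref{gradient}, at order $M$. By \eqref{slow} and Lemma \ref{l:local}(b), the remainders at $x_0$ are $O(\tau^{-M-1}\log^p\tau)$, together with their derivatives.
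\end{proof}

\section{Nonlinear instability}\label{s:main}

For $u=(\eta,w)$, put
\[
\Delta u(x)=\eta(x+P)-\eta(x).
\]
By (T1) and (T2), $\Delta\varphi_1$ is a sum of six nonzero Bloch waves whose exponents are distinct modulo $\kappa$. So there is $d_0>0$ such that, for all $t$ and $\theta$,
\begin{equation}\label{ms}
\lim_{T\to\infty}\frac1{2T}\int_{-T}^T|\Delta\varphi_1|^2\,dx=4d_0^2 .
\end{equation}

\subsection{Quasi-periodic and subharmonic perturbations}

\begin{theorem}[Solutions issuing from the wave]\label{t:qp}
Let $(\beta,\kappa)\in\cS$ and let $\eps\ne0$ be sufficiently small. For every $s$, equation \eqref{ham} has a solution $U(t,x,\theta)$ of class {\rm(Q)} on some interval $(-\infty,-t_1]$ such that, for every $\theta$,
\[
U=u_*+|t|^{-1}\varphi_1+O(|t|^{-3/2})\quad\text{in }C^s,\qquad\sup_x|\Delta U|\ge d_0/|t| .
\]
Given $M$, we may further arrange that, for some $M'\geq M$,
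\begin{equation}\label{fine}
|Z^\alpha(U-u^{M'}|_{f=0})|\le C|t|^{-M}\qquad(|\alpha|\le s).
\end{equation}
\end{theorem}

\begin{proof}
Let $n=\max(30,s+4)$, and let $C_0$ exceed by $1$ the supremum of $|Z^\alpha\varphi_1|$ for $|\alpha|\le n+20$. Choose $N\ge\max(2M,4)$ as in Proposition \ref{p:shadow}. Take $M'=N+1$ and $u_a=u^{M'}|_{f=0}$.

By Lemma \ref{l:resid} with $\gamma=0$, the hypotheses of that proposition hold for some large $t_1$ and every $T>t_1$. Its bounds do not depend on $T$. As $T\to\infty$, a subsequence of the solutions converges locally in $C^{n-4}$ to a solution satisfying \eqref{fine}. The lower bound follows from \eqref{ms}, after increasing $t_1$.
\end{proof}

\begin{corollary}[Subharmonic instability]\label{c:sub}
Fix $\beta,\kappa,\eps,s$ as in Theorem \ref{t:qp}. There are Bond numbers arbitrarily close to $\beta$ for which, with the same $\kappa$ and $\eps$, the solution $U$ can be chosen periodic in $x$, with period an integer multiple of $P$.
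\end{corollary}

\begin{proof}
The constants in Sections \ref{s:form}, \ref{s:lin} and \ref{s:shadow} do not depend on $\mathbf k$. They are locally uniform in $\beta$, since they come by compactness from operators continuous in $\beta$. The function $\varphi_1$ is continuous in $(\beta,k_1)$. So one value of $M'$ serves for all $(\beta,k_1)$ near the pair used above. For this $M'$, Lemma \ref{l:formal} needs (T4) for only finitely many $m$, which is an open condition. Thus the construction works on a neighborhood of that pair.

At $\eps=0$ we have $\sum_{j=1}^3|W(k_j)|=W(\kappa)$ by \eqref{positive}, and hence $|k_j|<\kappa$. At fixed $\mathbf k$, it follows that
\[
2\,\partial_\beta\sum_{j=1}^3\Omega_j=\sum_{j=1}^3\frac{k_j^2\,|W(k_j)|}{1+\beta k_j^2}-\frac{\kappa^2\,W(\kappa)}{1+\beta\kappa^2}<0 .
\]
For small $\eps$, the map $(\beta,k_1)\mapsto(k_1,k_2)$ is therefore a local diffeomorphism. Choose a nearby point with $\mathbf k\in\kappa\mathbb Q^2$.
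\end{proof}

\subsection{Localized perturbations}

\begin{theorem}[Instability under localized perturbations]\label{t:main}
Let $(\beta,\kappa)\in\cS$ and let $\eps\ne0$ be sufficiently small. For every $s\geq0$, there are $\delta_0,C>0$ with the following property. For every sufficiently large $T$, there are a time $T'\le T$ and a solution $u$ of \eqref{ham}, with $u-u_*\in C([0,T'];H^s(\R))$, such that
\[
\|u(0)-u_*\|_{H^s(\R)}\le CT^{-1/8},\qquad
\frac1{2T}\int_{-T}^T|\eta(T',x+P)-\eta(T',x)|^2\,dx\ge\delta_0^2 .
\]
\end{theorem}

\begin{proof}
Fix an integer $n\geq\max(30,s+2)$. Choose $C_0$ as in the proof of Theorem \ref{t:qp}, and then $N\geq4$ as in Proposition \ref{p:shadow}. Put $M=11N+1$. Let $U$ and $M'$ satisfy \eqref{fine} for $|\alpha|\le n+22$, and define $D$ by
\[
(U-u^{M'}|_{f=0})(t,x,\theta)=D(-t,x,\theta-\boldsymbol\Omega t).
\]
Below, $t_1$ is large and fixed, and $T$ then tends to infinity.

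\emph{Step 1: the approximate solution.} Let
\[
\ell=T^{7/4},\qquad\gamma=T/\ell=T^{-3/4},\qquad f(x)=T\big(\sqrt{1+x^2/\ell^2}-1\big).
\]
For $-T-1\le t\le-t_1$, we have $|t|\le\tau\le2T\sqrt{1+x^2/\ell^2}$. Hence $|f'|\leq\gamma$ and $|\mathfrak f_i|\le C_i\gamma^i$. Also,
\begin{equation}\label{L2}
\|\tau^{-3/4}\|_{L^2(\R)}^2\le\int_\R(1+f)^{-3/2}\,dx\le C\ell\,T^{-1/2}=CT^{5/4}.
\end{equation}
With this $f$, put
\[
u_a(t,x)=u^{M'}(t,x,0)+D(\tau,x,-\boldsymbol\Omega t).
\]
For some $p$, the expansion
\begin{equation}\label{ua}
u_a-u_*=\tau^{-1}\varphi_1+O(\tau^{-3/2})+O(\gamma\tau^{-1}\log^p\tau)
\end{equation}
holds with $n+20$ derivatives. The last term is $O(\gamma|t|^{-1}\log^pT)$. This gives the first hypothesis of Proposition \ref{p:shadow}.

\emph{Step 2: two bounds for the residual.} We claim that, for $|\alpha|\le n+1$,
\begin{equation}\label{two}
|Z^\alpha\Res(u_a)|\le C\min\big(\tau^{-M}+\gamma^M\tau^{-1},\ \gamma\tau^{-3/4}\big).
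\end{equation}
The first bound follows from Lemma \ref{l:resid}, \eqref{fine}, \eqref{slow} and Lemma \ref{l:local}(b).

For the second, fix $x_0$ and freeze $f$ at the value $f(x_0)$. This turns $u_a$ into
\[
u^{x_0}(t,x)=U\big(t-f(x_0),\,x,\,-\boldsymbol\Omega f(x_0)\big),
\]
which is an exact solution. The difference $u_a-u^{x_0}$ comes from the terms with $j\ge1$, and from the change $|f(x)-f(x_0)|\le\gamma|x-x_0|$ in $\tau$. By \eqref{slow}, it is $O\big(\gamma(1+|x-x_0|)^2\,\tau(t,x_0)^{-3/4}\big)$, with $n+20$ derivatives. Lemma \ref{l:local}(b), applied to $\Res(u_a)-\Res(u^{x_0})$ at $x_0$, proves the second bound.

If $|t|\le T^{1/(10N)}$, the second bound and \eqref{L2} give
\[
\|Z^\alpha\Res(u_a)\|\le CT^{-1/8}\le T^{-1/10}\le|t|^{-N}.
\]
If $|t|\ge T^{1/(10N)}$, the first bound gives
\[
\|Z^\alpha\Res(u_a)\|\le CT^{5/8}\big(|t|^{-11N}+\gamma^M\big)\le CT^{-3/8}|t|^{-N}\le|t|^{-N}.
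\]

\emph{Step 3: conclusion.} Proposition \ref{p:shadow}, in setting (L), gives a solution $u$ on $[-T,-t_1]$ with $\|u-u_a\|_{H^{n-1}}\le C|t|^{-N/2}$. At $t=-T$ we have $\tau=T\sqrt{1+x^2/\ell^2}$. So \eqref{L2} and \eqref{ua} yield
\[
\|u(-T)-u_*\|_{H^s}\le C\big(\ell^{1/2}T^{-1}+\gamma T^{5/8}+T^{-N/2}\big)\le CT^{-1/8}.
\]
For $|x|\le2T$ we have $f\le2T^{-1/2}$. On this interval,
\[
u(-t_1)-u_*=t_1^{-1}\varphi_1+O(t_1^{-3/2})+o(1)\qquad\text{as }T\to\infty .
\]
By \eqref{ms}, the required lower bound holds with $\delta_0=d_0/t_1$, once $t_1$ and then $T$ are large. A translation in time completes the proof.
\end{proof}

\begin{remark*}
A modulation of the phase does not remove the instability. Suppose that $\eta(T',x+\psi(x))=\eta_*(x)+\zeta(x)$, where $\eta_*$ is the profile of the wave and $|\psi_x|\le\frac12$. Since $\eta$ is Lipschitz, comparing the points $x$ and $x+P$ gives
\[
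\|\psi_x\|_{L^2(\R)}+\|\zeta\|_{L^2(\R)}\ge C^{-1}\|\Delta u(T')\|_{L^2(\R)}\ge C^{-1}\delta_0T^{1/2}.
\]
The modulated distance, which Theorem \ref{t:lin} controls for all time under the linearized flow, thus grows from arbitrarily small to arbitrarily large under the nonlinear flow.
\end{remark*}

\end{document}
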